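\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
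\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\title[Subadditivity of Kodaira dimension in positive characteristic]{Subadditivity of Kodaira dimension for fibrations with abundant fibers in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon X\to T$ be a fibration of smooth projective varieties over an algebraically closed field of characteristic $p>0$, with geometric generic fiber integral and birational to a smooth projective variety $F$. We prove Iitaka's inequality $\kappa(X)\geq\kappa(F)+\kappa(T)$, together with Viehweg's refinement involving the variation of $f$, whenever $F$ has a good minimal model or, more generally, is abundant. This is the positive characteristic version of Kawamata's theorem of 1985. There is no restriction on $p$, on the dimensions, on the base, or on the action of Frobenius on the cohomology of $F$. In particular, the inequality holds unconditionally in relative dimension two, and for Calabi--Yau fibers of any dimension.

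The proof replaces Hodge theory by the Frobenius trace and by the monodromy groups of certain bundles of Frobenius jets.
\end{abstract}

\maketitle

\section{Introduction}

\emph{We work over an algebraically closed field $k$ of characteristic $p>0$, except when recalling results over $\mathbb C$.}

Let $f\colon X\to T$ be a fibration of smooth projective varieties with integral geometric generic fiber. Let $F$ be a smooth projective birational model of that fiber, and suppose that $\kappa(F)\geq0$. Iitaka's conjecture, in the form given to it by Viehweg \cite{Vie83}, predicts that
\begin{equation}\label{eq:main}
\begin{aligned}
\kappa(K_{X/T})&\geq\kappa(F)+\Var(f),\\
\kappa(K_X)&\geq\kappa(F)+\max\{\kappa(T),\Var(f)\}\qquad\text{if }\kappa(T)\geq0 .
\end{aligned}
\end{equation}
Here $\Var(f)$ counts the birational moduli of the fibers (Definition~\ref{def:abundant}). Over $\mathbb C$, this was proved by Koll\'ar \cite{Kol87} for $F$ of general type, and by Kawamata \cite{Kaw85} whenever $F$ has a good minimal model. A proof of $\kappa(X)\geq\kappa(F)+\kappa(T)$ for arbitrary $F$ in characteristic zero has recently been announced \cite{OAIa}. These proofs rest on the positivity of Hodge bundles.

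In characteristic $p$, the inequality $\kappa(X)\geq\kappa(F)+\kappa(T)$ has been established
\begin{itemize}
\item in relative dimension one \cite{CZ15};
\item for threefolds with smooth generic fiber, if $p>5$ \cite{BCZ18,EZ18};
\item over a base of general type, if the Hasse--Witt matrix of the fiber is not nilpotent \cite{Pat18};
\item over special bases, if the canonical ring of the fiber is finitely generated and its Frobenius stable part is large enough \cite{Eji17,Eji19}.
\end{itemize}
For an arbitrary base and arbitrary relative dimension, Patakfalvi \cite{Pat25} showed that $K_{X/T}$ is pseudo-effective when the geometric generic fiber is integral and not uniruled. Pseudo-effectivity, however, produces no sections. On the negative side, Cascini, Ejiri, Koll\'ar and Zhang \cite{CEKZ21} showed that subadditivity fails if $\kappa(F)$ is replaced by the Kodaira dimension of the generic fiber over $k(T)$. They single out the version with $\kappa(F)$ as one that should remain true.

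We prove that version, and all of \eqref{eq:main}, in the generality of Kawamata's theorem. Call a smooth projective variety $F$ \emph{abundant} if $\kappa(F)\geq0$ and $h^0(F,D+mK_F)=O(m^{\kappa(F)})$ for every divisor $D$. Varieties with a good minimal model are abundant, so conjecturally every $F$ with $\kappa(F)\geq0$ is.

\begin{theorem}[Smooth case of Theorem~\ref{thm:general}]\label{thm:intro}
Let $f\colon X\to T$ be a surjective morphism of smooth projective varieties over $k$. Suppose that its geometric generic fiber is integral and birational to an abundant smooth projective variety $F$. Then the inequalities \eqref{eq:main} hold.
\end{theorem}

The variety $F$ may be supersingular, uniruled or non-liftable, and the general fibers of its Iitaka fibration may be singular or non-reduced. If $F$ has a good minimal model, nothing is required of the $F$-singularities of that model.

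\begin{corollary}\label{cor:cases}
Let $f\colon X\to T$ be a surjective morphism of smooth projective varieties over $k$, with geometric generic fiber integral and birational to a smooth projective variety $F$. Then $\kappa(X)\geq\kappa(F)+\kappa(T)$ in each of the following cases, and \eqref{eq:main} holds if moreover $\kappa(F)\geq0$:
\begin{enumerate}
\item $F$ has a good minimal model, for instance $K_F$ is semi-ample;
\item $\dim F\leq2$;
\item $\kappa(F)\geq\dim F-1$.
\end{enumerate}
\end{corollary}

Case (2) settles $C_{n,n-2}$, in the version above, for all $n$ and $p$. It also shows that in relative dimension two the pseudo-effective divisor of \cite{Pat25} has an effective multiple. Threefolds have smooth projective models \cite{CP}, and for $p>3$ those with $\kappa\geq0$ have minimal models \cite{HX15,HW22}. Threefold abundance has recently been announced for $p>42$ in \cite{BWX26}, and its last open case for $p>3$ in \cite{OAIb}. Granting these preprints, case (1) covers relative dimension three, and hence all fourfolds, in the same characteristics. Nothing else in this article depends on them.

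For Calabi--Yau fibers we obtain a statement that over $\mathbb C$ is deduced from the period map.

\begin{corollary}\label{cor:hodge}
Let $f\colon X\to T$ be a smooth morphism of smooth projective varieties over $k$, with connected fibers on which $\omega_{X/T}^m$ is trivial for some $m>0$. Then $\kappa(T,f_*\omega^m_{X/T})\geq\Var(f)$. In particular, the Hodge line bundle of a family of maximal variation is big.
\end{corollary}

We do not treat non-abundant fibers, or fibers without a smooth projective model. The conjectures on good minimal models and on resolution of singularities predict that neither case arises when $\kappa\geq0$.

\subsection{Organization of the article and outline of the proof}

The main step is Theorem~\ref{thm:maxvar}: for a family of maximal variation, $K_{X/T}$ dominates a small multiple of an ample divisor $H$ of the base. Section~\ref{sec:proof} deduces Theorem~\ref{thm:intro} from it. This reduction follows Viehweg \cite{Vie83}, with the reduced fiber theorem in place of semi-stable reduction.

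Section~\ref{sec:trace} filters the sections on the generic fiber by how negatively they can be twisted by $H$, and bounds this filtration from below. The argument combines the Frobenius trace method of \cite{Pat14,Eji17} with the iteration that Siu \cite{Siu98} and P\u aun \cite{Pau07} used for the invariance of plurigenera. Abundance enters only through Lemma~\ref{lem:functional}.

Section~\ref{sec:flat} assumes that Theorem~\ref{thm:maxvar} fails. As in \cite{Pat25}, we test $K_{X/T}$ against a functional that is non-negative on effective divisors. Here the degree of $K_{X/T}$ is zero, and we must show that the family has fewer moduli than assumed. Let $Z$ be the base of the relative Iitaka fibration. There are three steps.
\begin{enumerate}
\item The bundles of Frobenius jets of $X/T$ are flat with respect to the functional. We transfer this flatness to $Z/T$ and to the infinitesimal neighborhoods of the generic fiber of $X\dashrightarrow Z$.
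\item Flat bundles have monodromy groups. A torus in the part of the monodromy that acts trivially on $Z$ would make $F$ separably uniruled. So this part has an invariant section, which yields a divisor of degree zero that is big on $F$.
\item Section~\ref{sec:trace} turns that divisor into a flat homogeneous coordinate ring for a birational model of $F$. Such a ring descends to a smaller field.
\end{enumerate}
Our flat bundles are a variant of the numerically flat bundles of \cite{Nor76,DPS94,Lan11}, described by lattices as in the theory of adelic curves \cite{CM20}. Frobenius jets appear in \cite{MS14}. For the passage from a flat section ring to isotriviality in characteristic $p$, see \cite{PZ19}.

\section{Notation}

The letter $q$ always denotes a power of $p$, and $E^q$ is the subfield of $q$-th powers of a field $E$. For subspaces $U,U'$ of a field, $UU'$ is the span of the products, and $U^{\cdot j}$ is the $j$-fold product of $U$.

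Divisors are integral Weil divisors unless stated otherwise. We identify a prime divisor with its valuation $v$, and write $\sO_v$ for its local ring and $D_v$ for the coefficient of $v$ in $D$. A \emph{cover} of a normal variety is its normalization in a finite extension of the function field. Recall that a divisorial valuation restricts on any subfield containing $k$ to a trivial or a divisorial valuation. It becomes a prime divisor after finitely many blow-ups of its centers \cite[Lemma~2.45]{KM98}.

\subsection{Abundance and variation}

\begin{definition}\label{def:abundant}
Let $f\colon X\to T$ have integral geometric generic fiber. Then $\Var(f)$ is the least transcendence degree over $k$ of an algebraically closed field $k_0$, with $k\subseteq k_0\subseteq\overline{k(T)}$, such that this fiber is birational to the base change of a $k_0$-variety.
\end{definition}

\begin{lemma}\label{lem:abundant}
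Being abundant is a birational invariant of smooth projective varieties, and it is unaffected by extension of the algebraically closed ground field. If $\kappa(F)\geq0$, then $F$ is abundant when it has a good minimal model or when $\kappa(F)\geq\dim F-1$.
\end{lemma}

\begin{proof}
It suffices to test the multiples of one ample divisor, which gives the claim about field extensions.

Let $F'$ be normal, projective and birational to $F$, and let $\pi\colon Y\to F$ and $\pi'\colon Y\to F'$ be a common normal model. Since $F$ is smooth, $K_Y\geq\pi^*K_F$. Hence
\[
h^0(F,D+mK_F)\leq h^0(F',\pi'_*\pi^*D+mK_{F'}).
\]
This gives birational invariance. If $F'$ is a good minimal model, then $K_{F'}$ is semi-ample of Iitaka dimension $\kappa(F)$, so the right side is $O(m^{\kappa(F)})$. Finally, for a very ample divisor $D$, restriction to $D$ gives $h^0(D+mK_F)\leq h^0(mK_F)+O(m^{\dim F-1})$.
\end{proof}

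\subsection{Smoothness in codimension one}

A dominant morphism $Y\to T$ of normal varieties is \emph{smooth in codimension one} if it is smooth outside a closed subset of $Y$ of codimension at least two. Then every prime divisor of $Y$ is either \emph{horizontal}, meaning that it dominates $T$, or lies over a prime divisor of $T$. We define $K_{Y/T}$ by $\det\Omega_{Y/T}$ on the smooth locus.

\begin{lemma}\label{lem:reduced}
Let $Y\to T$ be a dominant morphism of normal varieties with integral geometric generic fiber. Suppose that it maps no prime divisor into a subset of codimension two. For a cover $T'\to T$, let $Y'$ be the cover of $Y$ with function field $k(Y)\otimes_{k(T)}k(T')$.
\begin{enumerate}
\item For some $T'$, the morphism $Y'\to T'$ is smooth in codimension one.
\item If $Y\to T$ is smooth in codimension one, then so is $Y'\to T'$ for every $T'$, and $K_{Y'/T'}$ is the pullback of $K_{Y/T}$.
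\end{enumerate}
\end{lemma}

\begin{proof}
Over the smooth locus of $Y\to T$ we have $Y'=Y\times_TT'$, which proves (2). For (1), first take a cover after which the generic fiber is geometrically normal. Only finitely many prime divisors then lie in the non-smooth locus, and none is horizontal. Now use the reduced fiber theorem \cite[Lemma~2.13]{dJ96}: a normal integral scheme, flat and of finite type over an excellent discrete valuation ring, becomes smooth at the generic points of its special fiber after a finite base change and normalization.
\end{proof}

\subsection{A lemma on fields}

\begin{lemma}\label{lem:fields}
Let $E$ be a field.
\begin{enumerate}
\item Let $E_1\supseteq E_2\supseteq\cdots$ be subfields of $E$. Finitely many elements of $E$ that are linearly independent over $\bigcap_iE_i$ are linearly independent over $E_i$ for $i\gg0$.
\item If $E$ is finitely generated over a perfect field, and $R$ is an intermediate field that is algebraically closed in $E$, then $\bigcap_qE^qR=R$.
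\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction, assume that $x_1,\dots,x_{r-1}$ are independent over every $E_i$. If $x_r$ is a linear combination of them over every $E_i$, then the coefficients are unique and lie in $\bigcap_iE_i$.

(2) Put $R_q=E^qR$ and $R_\infty=\bigcap_qR_q$. We have $R_{pq}=R_q^pR$, and $R$ is finite over $R^p$. So (1), applied to the fields $R_q^p$, gives $R_\infty=R_\infty^pR$. Hence $\Omega_{R_\infty/R}=0$. Since $R_\infty$ is finitely generated over $R$, it is algebraic over $R$.
\end{proof}

\section{Positivity from the Frobenius trace}\label{sec:trace}

This section and the next prove the following statement.

\begin{theorem}\label{thm:maxvar}
Let $f\colon X\to T$ be a surjective morphism of normal projective varieties that is smooth in codimension one. Suppose that the geometric generic fiber is smooth, connected and abundant, and that $\Var(f)=\dim T$. If $H$ is an ample Cartier divisor on $T$, then $K_{X/T}-\eps f^*H$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor for some rational $\eps>0$.
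\end{theorem}

\subsection{The relative Iitaka fibration and the filtration}

\begin{notation}\label{not:setup}
We may assume that $\dim T>0$ and that $H$ is effective. All pullbacks of $H$ are again denoted by $H$. Put $K=K_{X/T}$. Let $\bK$ be the perfect closure of $k(T)$, and put
\[
F=X_{\bK},\qquad n=\dim F,\qquad d=\kappa(F),\qquad E=\bK(X):=k(X)\otimes_{k(T)}\bK .
\]
Let $k(Z)\subseteq k(X)$ be the subfield generated over $k(T)$ by the ratios of pluricanonical forms of equal degree on the generic fiber, and put $R=\bK(Z):=k(Z)\otimes_{k(T)}\bK$. Canonical rings are integrally closed in the corresponding rings of rational sections. So $k(Z)$ is algebraically closed in $k(X)$, and $R$ is algebraically closed in $E$. The extension $E/R$ need not be separable.

We choose a normal model $Z\to T$ of $k(Z)$ \emph{whose prime divisors are exactly the non-trivial restrictions of the prime divisors of $X$}. By generic flatness, any normal projective model over $T$ has this property up to finitely many exceptions. It suffices to extract the missing divisors and to delete the superfluous ones. Thus $Z$ need not be proper. We write $g\colon X\dashrightarrow Z$ for the rational map and $g^*$ for the pullback of divisors.

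Theorem~\ref{thm:maxvar} may be checked after base change by a cover of $T$. By Lemma~\ref{lem:reduced}, we may therefore assume that $Z\to T$ is smooth in codimension one.

Fix $M\sim m_0K$ that is effective on the generic fiber and such that $H^0(F,M)$ generates the field $R$. Let $A$ be the largest $\bQ$-divisor on $Z$ with $g^*A\leq M$. After replacing $M$ by a multiple, $A$ is integral.
\end{notation}

Let $Y$ be $X$ or $Z$, and let $c$ be its relative dimension over $T$. The prime divisors of $Y$ extend uniquely to valuations of $\bK(Y)$. For a divisor $D$ on $Y$ and $t\in\bR$, put
\begin{align*}
H^0(D)&=\{a\in\bK(Y)\mid v(a)+D_v\geq0\text{ for all horizontal }v\}=H^0(Y_{\bK},D),\\
\Gamma(D,t)&=\{a\in\bK(Y)\mid v(a)+D_v\geq tH_v\text{ for all }v\}.
\end{align*}
By the choice of $Z$ and $A$,
\begin{equation}\label{eq:AM}
H^0(jA)=H^0(jM)\quad\text{and}\quad\Gamma(jA,t)=\Gamma(jM,t)\qquad(j\geq0).
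\end{equation}

A non-zero $\bK$-subspace $W\subseteq\bK(Y)$ is \emph{birational} if the ratios of its elements generate $\bK(Y)$. Then there are $w_0,\dots,w_c\in W$ such that the $w_i/w_0$ form a separating transcendence basis. Consequently
\begin{equation}\label{eq:span}
W^{\cdot j}\text{ spans }\bK(Y)\text{ over }\bK(Y)^q\text{ for }j\geq c(q-1).
\end{equation}
If $W=H^0(B)$, then along any horizontal prime divisor some non-zero homogeneous polynomial in the sections $w_i$ vanishes. Therefore
\begin{equation}\label{eq:big}
H^0(B)\text{ birational}\quad\Longrightarrow\quad H^0(jB-D)\neq0\text{ for every $D$ and all }j\gg0 .
\end{equation}
Applying this to $B=A$ and using \eqref{eq:AM}, we see that the direct image on $T$ of any $\sO_Z(D)$ is coherent. In particular, all the spaces $H^0(D)$ are finite-dimensional.

We define
\[
V^t(D)=\text{the $\bK$-span of }\Gamma(D,t-\eps)\qquad(0<\eps\ll1).
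\]
This is a decreasing filtration of $H^0(D)$, with $V^t(D)=V^{t-\eps}(D)$ for $0<\eps\ll1$. It is multiplicative, in the sense that $V^t(D)V^{t'}(D')\subseteq V^{t+t'}(D+D')$. Since $H$ is ample, $V^t(D)=H^0(D)$ for $t\ll0$.

Fix a rational relative top form $\omega$ on $Y$ with divisor $K_{Y/T}$. For $q=p^e$, define $\Tr_q\colon\bK(Y)\to\bK(Y)$ by $\Tr_q(a)\,\omega=\mathsf C^e(a\omega)$, where $\mathsf C$ is the Cartier operator over the perfect field $\bK$. This map is additive and non-zero, and $\Tr_q(a^qb)=a\Tr_q(b)$. Moreover,
\begin{equation}\label{eq:trace}
\Tr_q\Gamma(K_{Y/T}+qD,t)\subseteq\Gamma(K_{Y/T}+D,t/q),
\end{equation}
and the same holds with $V^t$ in place of $\Gamma(\,\cdot\,,t)$. To see this, let $y_1,\dots,y_c$ be \'etale coordinates over $T$ at a prime divisor $v$. The valuation ring of $v$ in $\bK(Y)$ is the base change of $\sO_v$ to the perfection of $T$. It is free over its subring of $q$-th powers, with basis the monomials $y^I$ for $0\leq I_i<q$. The operator $\mathsf C^e$ sends $y^Idy$ to $dy$ or to $0$. Since all elements of $\bK$ are $q$-th powers, \eqref{eq:trace} follows.

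\subsection{Slopes of adjoint divisors}

\begin{definition}
A divisor $B$ on $Y$ has \emph{slope at least $t$} if there are a divisor $L_0$, an element $0\neq u\in H^0(L_0)$ and a constant $C$ such that
\[
u\,H^0(B)^{\cdot j}\subseteq V^{jt-C}(L_0+jB)\qquad\text{for all }j\geq0 .
\]
\end{definition}

This depends only on the linear equivalence class of $B$. If $lB$ has slope at least $lt$ for some $l>0$, then $B$ has slope at least $t$.

\begin{proposition}\label{prop:slope}
Let $D$ be a divisor on $X$, and let $0\neq\delta\in\Gamma(D,t)$. Let $m$ be an integer larger than the multiplicity of $\divi(\delta)+D$ at every point of $F$. Then $B=mK+D$ has slope at least $t$.
\end{proposition}

\begin{proof}
We claim that if $L_0$ is sufficiently ample on $F$ and $L_1=L_0+B$, then for every divisor $S$, every $s\in H^0(S)$ and every $a\in\bR$,
\begin{equation}\label{eq:step}
sH^0(L_0)\subseteq V^a(S+L_0)\quad\Longrightarrow\quad sH^0(L_1)\subseteq V^{a+t}(S+L_1).
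\end{equation}
Since $H^0(B)H^0(L_0)\subseteq H^0(L_1)$, induction on $j$ then gives $H^0(B)^{\cdot j}H^0(L_0)\subseteq V^{jt-C}(L_0+jB)$, as required.

Suppose first that $p\nmid m$, and assume only that the multiplicities are at most $m$. Choose $q>1$ with $q-1=rm$ for an integer $r$. The section $\delta^r$ has multiplicity less than $q$ at each closed point $x\in F$, so it does not lie in $\mathfrak m_x^{[q]}$. As $F$ is smooth, the map
\[
\Tr_q(\delta^r\,\cdot\,)\colon\ \mathrm{Fr}_{q,*}\,\sO_F\bigl((1-q)K-rD\bigr)\longrightarrow\sO_F
\]
is surjective, where $\mathrm{Fr}_q$ is the $q$-th power Frobenius. Twist it by $L_1$, and note that $qL_1+(1-q)K-rD=rL_0+(q-r)L_1$. For $L_0$ sufficiently ample, the twisted map is surjective on global sections, and so are the multiplication maps. Thus
\[
H^0(L_1)=\Tr_q\bigl(\delta^r\,H^0(L_0)^{\cdot r}\,H^0(L_1)^{\cdot(q-r)}\bigr).
\]
Assume the left side of \eqref{eq:step}, and choose any $b$ with $sH^0(L_1)\subseteq V^b(S+L_1)$. We have
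\[
s\Tr_q(\delta^ru_1\cdots u_q)=\Tr_q\bigl(\delta^r(su_1)\cdots(su_q)\bigr).
\]
So by \eqref{eq:trace}, we may replace $b$ by $\frac rq(a+t)+\frac{q-r}qb$. Under iteration these numbers converge to $a+t$, which proves \eqref{eq:step}.

If $p\mid m$, apply the case just proved to $(m-1,D,\delta,t)$, and then to $(1,0,1,0)$.
\end{proof}

The next lemma removes the auxiliary divisor $L_0$ and the constant $C$.

\begin{lemma}\label{lem:sharp}
Let $B$ be a divisor on $Y$ of slope at least $t$, with $H^0(B)$ birational. There is a constant $C$ such that
\[
\Tr_qV^{q(c+2)t-C}\bigl(K_{Y/T}+q(c+2)B\bigr)
\]
is birational for all $q\gg0$. In particular, $V^{(c+2)t}\bigl(K_{Y/T}+(c+2)B\bigr)$ is birational.
\end{lemma}

\begin{proof}
Put $W=H^0(B)$. By \eqref{eq:big}, we may multiply $u$ by a non-zero element of $H^0(K_{Y/T}+j_0B-L_0)$ for some $j_0$. After enlarging $C$, we then have
\[
uW^{\cdot(j-j_0)}\subseteq V^{jt-C}(K_{Y/T}+jB)\qquad(j\geq j_0).
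\]
Let $q\geq j_0$. By \eqref{eq:span}, there is $w\in W^{\cdot(q(c+1)-j_0)}$ with $u'=\Tr_q(uw)\neq0$. The space in the statement contains $\Tr_q(uwW^{\cdot q})\supseteq u'W$, so it is birational. The last assertion follows from \eqref{eq:trace} by letting $q$ grow.
\end{proof}

\subsection{Consequences of abundance}

\begin{lemma}\label{lem:lattice}
Let $\sE_0\subseteq k(X)$ be a finite-dimensional $k(Z)$-subspace with a fixed basis. If a prime divisor $v$ of $X$ lies over a prime divisor $z$ of $Z$, then $\sE_0\cap\sO_v$ is a finitely generated $\sO_z$-module. For all but finitely many such $v$, it is generated by the fixed basis.
\end{lemma}

\begin{proof}
The completion $\widehat{k(Z)}$ at $z$ is separable over $k(Z)$ by excellence, and $k(Z)$ is algebraically closed in $k(X)$. So $k(X)\otimes_{k(Z)}\widehat{k(Z)}$ is a domain, and $\sO_v\otimes_{\sO_z}\widehat\sO_z$ is a Noetherian domain. By Krull's intersection theorem, the latter embeds in $\widehat\sO_v$. Hence $v$ defines a norm on $\sE_0\otimes_{k(Z)}\widehat{k(Z)}$. All norms on a finite-dimensional space over a complete field are equivalent, which gives the first claim.

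By generic freeness, $g$ restricts to a morphism of affine open sets $X^\circ\to Z^\circ$ such that the fixed basis generates $\sE_0\cap\sO(X^\circ)$ over $\sO(Z^\circ)$. Its generic fiber is geometrically irreducible. So, after shrinking $Z^\circ$, each prime divisor $z$ of $Z^\circ$ has exactly one prime divisor $v$ of $X$ above it, and $v$ meets $X^\circ$. By normality, $\sE_0\cap\sO_v=\sE_0\cap(\sO(X^\circ)\otimes\sO_z)$. This gives the second claim.
\end{proof}

For a divisor $D$ on $X$, let $\sE(D)\subseteq E$ be the $R$-span of the increasing union $\bigcup_{N\geq0}H^0(D+NM)$.

\begin{lemma}\label{lem:functional}
\leavevmode
\begin{enumerate}
\item The space $\sE(D)$ is finite-dimensional over $R$.
\item There are a basis $\phi_1,\dots,\phi_r$ of its dual and constants $j_0,C$ such that
\[
\phi_i\,\Gamma(D+NM,t)\subseteq\Gamma\bigl((N+j_0)A,\,t-C\bigr)\qquad\text{for all }i,\ N\geq0,\ t\in\bR.
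\]
\item The divisor $A$ has slope at least $0$. There is a constant $C$ such that, for each $q$, the space $V^{-C}(jA)$ spans $R$ over $R^q$ for all $j\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $H^0(D+N_0M)$ contains $r$ elements independent over $R$, then $h^0(D+(N_0+N)M)\geq r\,h^0(NM)\geq rN^d/d!$ for all $N$. Since $F$ is abundant, this bounds $r$ independently of $N_0$.

(2) We have $\sE(D)=\sE_0\otimes_{k(T)}\bK$ for a $k(Z)$-subspace $\sE_0\subseteq k(X)$. Let $\phi$ be a coordinate functional of $\sE_0$. For each prime divisor $z$ of $Z$, the maximality of $A$ provides a prime divisor $v$ over $z$ with $M_v=(g^*A)_v$. By Lemma~\ref{lem:lattice}, the pole order at $z$ of the elements of $\phi(\sE_0\cap\sO_v)$ is bounded, and for almost all $z$ there are no poles. The same bounds hold over $\bK$, since the valuation rings of $v$ and $z$ over $\bK$ are obtained by flat base change. As $\phi$ is $R$-linear, we get a divisor $A_0$ on $Z$ with
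\[
\phi\,\Gamma(D+NM,t)\subseteq\Gamma(A_0+NA,t)\qquad\text{for all $N$ and $t$.}
\]
Now multiply $\phi$ by a non-zero element of $\Gamma(j_0A-A_0,-C)$. One exists for suitable $j_0$ and $C$ by \eqref{eq:big}.

(3) By Proposition~\ref{prop:slope} with $D=0$ and $\delta=1$, there are $L_0$ and $u\neq0$ with $uH^0(M)^{\cdot j}\subseteq V^{-C}(L_0+jM)$ for all $j$. Apply (2) to $L_0$, and choose $\phi_i$ with $\phi_i(u)\neq0$. After enlarging $C$, we get $\phi_i(u)H^0(A)^{\cdot j}\subseteq V^{-C}((j+j_0)A)$. Both claims follow, the second by \eqref{eq:span}.
\end{proof}

\subsection{A threshold}

Fix a very ample divisor $L$ on $X$, and put
\[
\Lambda=K+(n+2)L .
\]
Let $\theta\in(0,\infty]$ be the supremum of the $t\in\bQ$ such that $L+NK-tH$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor for some rational $N\geq0$.

\begin{proposition}\label{prop:threshold}
\leavevmode
\begin{enumerate}
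\item If $\theta=\infty$, then the conclusion of Theorem~\ref{thm:maxvar} holds.
\item If $\theta<\infty$, then there is a birational $R$-subspace $\sE\subseteq\sE(\Lambda)$ that has the following property for every $t<(n+2)\theta$:
\begin{equation}\label{eq:dense}
\text{for every $q$, the set }\ \sE\cap\bigcup_{N\geq0}\Gamma(\Lambda+qNM,t)\ \text{ spans $\sE$ over $R^q$.}
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t'<\theta$. There is a non-zero $\delta\in\Gamma(a(L+N_0K),at')$ for some $N_0$ and some integer $a>0$. For $N\gg0$ we have $a(L+NM)\sim mK+a(L+N_0K)$ with $m$ large. By Proposition~\ref{prop:slope}, the divisor $B=L+NM$ then has slope at least $t'$. The space $H^0(B)\supseteq H^0(L)$ is birational.

(1) Lemma~\ref{lem:sharp} gives a non-zero element of $\Gamma(\Lambda+(n+2)NM,(n+2)t'-1)$. Apply Lemma~\ref{lem:functional}(2) with $D=\Lambda$; its constants do not depend on $t'$. For $t'\gg0$ we obtain a non-zero element of $\Gamma(N'A,1)=\Gamma(N'M,1)$ with $N'>0$. Some power of it lies in $k(X)$, so a multiple of $N'M-H$ has a non-zero section.

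(2) For fixed $t$, property \eqref{eq:dense} is preserved by sums of $R$-subspaces. Let $\sE^t$ be the largest $R$-subspace of $\sE(\Lambda)$ that has it. These spaces decrease as $t$ increases, so they are constant for $t$ just below $(n+2)\theta$. It therefore suffices to show that each $\sE^t$ with $t<(n+2)\theta$ is birational.

Choose $t'<\theta$ with $(n+2)t'>t$, and choose $B=L+NM$ as above. Let $C$ be a constant that works in both Lemma~\ref{lem:sharp} and Lemma~\ref{lem:functional}(3). For $q_1\gg0$, put
\[
V=V^{q_1(n+2)t'-C}\bigl(K+q_1(n+2)B\bigr),\qquad\sE'=\Tr_{q_1}(RV).
\]
Then $\sE'$ is an $R$-subspace, and it is birational by Lemma~\ref{lem:sharp}. Given $q$, take $j$ so that $q$ divides $(n+2)N+j$ and so that $V^{-C}(q_1jM)$ spans $R$ over $R^{qq_1}$. Then $\sE'$ is spanned over $R^q$ by $\Tr_{q_1}(V^{-C}(q_1jM)\,V)$. By \eqref{eq:trace}, the latter space is spanned over $\bK$ by elements of
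\[
\Gamma\Bigl(\Lambda+\bigl((n+2)N+j\bigr)M,\ (n+2)t'-\frac{2C+1}{q_1}\Bigr).
\]
If $q_1$ is large, the second argument exceeds $t$. Hence $\sE'\subseteq\sE^t$.
\end{proof}

\section{Flat bundles and families of maximal variation}\label{sec:flat}

We keep the notation of Section~\ref{sec:trace}. \emph{Throughout this section we assume that $\theta<\infty$.} We will deduce that $\Var(f)<\dim T$. By Proposition~\ref{prop:threshold}(1), this proves Theorem~\ref{thm:maxvar}.

\subsection{The degree function}

\begin{lemma}\label{lem:degree}
There is a linear map $\deg\colon\Cl(X)\otimes\bR\to\bR$, non-negative on effective divisors, such that
\[
\deg H=1,\qquad\deg L\leq\theta,\qquad\deg K=\deg g^*A=0 .
\]
In particular, $M_v=(g^*A)_v$ for every prime divisor $v$ of positive degree.
\end{lemma}

\begin{proof}
Consider the convex cone of classes $\eps L+D$ with $\eps>0$ and $D$ an effective $\bR$-divisor. Every class becomes effective after adding a multiple of $L$, so this cone meets each line in an open set. It is disjoint from the cone spanned by $K$ and $L-\theta H$. Otherwise a small perturbation would give an effective rational class $L+NK-tH$ with $N\geq0$ and $t>\theta$.

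By the Hahn--Banach theorem, some linear functional is positive on the first cone and non-positive on the second. It is non-negative on effective divisors, and it satisfies $\deg K\leq0$ and $0<\deg L\leq\theta\deg H$. We normalize it by $\deg H=1$.

By Lemma~\ref{lem:functional}(3), the class $jg^*A+(C+1)H$ is effective for $j\gg0$. Hence $0\leq\deg g^*A\leq\deg M\leq0$. The last claim follows because $M-g^*A$ is effective.
\end{proof}

The degree of a divisor on $Z$ or $T$ is defined as the degree of its pullback to $X$. The degree of a divisor on a cover of $X$, $Z$ or $T$ is defined as the degree of its pushforward, divided by the degree of the cover. Principal divisors have degree zero. All pullbacks between these covers preserve degrees. Indeed, conjugate divisors have equal degrees, and they have conjugate pullbacks because $k(T)$ and $k(Z)$ are algebraically closed in $k(X)$.

A \emph{place} is a prime divisor of positive degree.

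\subsection{The category of flat bundles}

Let $Y$ be $X$, $Z$ or $T$, and let $\Omega=\overline{k(Y)}$. A \emph{bundle over $Y$} consists of
\begin{itemize}
\item a finite-dimensional vector space $\sV$ over the function field of a cover of $Y$, and
\item an $\sO_v$-lattice $\sV_v\subseteq\sV$ for each place $v$ of that cover,
\end{itemize}
such that any given basis of $\sV$ generates almost all the $\sV_v$. We identify a bundle with its pullbacks to further covers, so it has an underlying $\Omega$-vector space. A \emph{morphism} is an $\Omega$-linear map that sends lattices into lattices.

Subspaces, quotients, duals and tensor products carry the induced lattices. Bundles pull back from $T$ to $Z$ and from $Z$ to $X$. A divisor $D$ defines a line bundle $\sO(D)$. Every line bundle has an $r$-th root for each $r\geq1$, defined on a sufficiently ramified cover. We put
\[
\deg\sV=\sum_v\ord_v(s)\deg v\qquad\text{for any }0\neq s\in\det\sV .
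\]
The degree is additive with respect to subspaces and quotients. For a bijective morphism $\sV\to\sV'$ we have $\deg\sV\leq\deg\sV'$, with equality only for an isomorphism.

\begin{definition}
A bundle is \emph{semi-positive} if, for every $\eps>0$, it is spanned over $\Omega$ by lines of degree at least $-\eps$. It is \emph{flat} if it is semi-positive and has degree at most $0$.
\end{definition}

Semi-positivity passes to direct sums, tensor products, pullbacks and targets of surjective morphisms. Choosing a basis among the spanning lines shows that a semi-positive bundle has non-negative degree. So flat bundles have degree zero, and their subspaces have degree at most zero.

\begin{lemma}\label{lem:category}
The image of a morphism from a semi-positive bundle to a flat bundle is flat. Flat bundles are closed under direct sums, tensor products, duals, kernels and cokernels. They form a Tannakian category over the algebraically closed field
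\[
\Omega_0=\{a\in\Omega\mid v(a)\geq0\text{ for all places }v\},
\]
and the underlying $\Omega$-vector space is a fiber functor.
\end{lemma}

\begin{proof}
Sums and tensor products are clear. For duals, use $\sV^\vee=\bigwedge^{\rk\sV-1}\sV\otimes(\det\sV)^{-1}$.

For a morphism from a semi-positive bundle to a flat one, we have $0\leq\deg(\mathrm{coim})\leq\deg(\mathrm{im})\leq0$. So the coimage maps isomorphically to the image, and both are flat. The cokernel is semi-positive of degree zero, hence flat. If the source is flat, then the dual of the kernel is a degree zero quotient of a flat bundle, so the kernel is flat.

The category is therefore abelian and rigid, and the endomorphism ring of its unit is $\Omega_0$. Since principal divisors have degree zero, $\Omega_0$ is a field. It is integrally closed in $\Omega$, hence algebraically closed.
\end{proof}

For a flat bundle $\sV$, let $\langle\sV\rangle$ be the full subcategory of flat subquotients of finite sums of tensor products of $\sV$ and $\sV^\vee$. We use Tannakian duality in the following form \cite[1.12, 1.13 and Corollaire~6.20]{Del90}, \cite[\S2]{DM82}.
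\begin{enumerate}
\item[(T1)] The tensor category $\langle\sV\rangle$ is equivalent to the category of representations of a linear algebraic group scheme over $\Omega_0$. Under this equivalence, our fiber functor is isomorphic to the base change of the forgetful functor from $\Omega_0$ to $\Omega$.
\item[(T2)] Let $\Pi(\sV)\subseteq GL(\sV)$ be the automorphism group scheme, over $\Omega$, of our fiber functor on $\langle\sV\rangle$. If $\sV'\in\langle\sV\rangle$, then $\Pi(\sV)\to\Pi(\sV')$ is faithfully flat. The invariants of its kernel in any object of $\langle\sV\rangle$ form a subobject, and this subobject lies in $\langle\sV'\rangle$.
\end{enumerate}

\subsection{Frobenius jets}

Let $Y$ be $X$ or $Z$, of relative dimension $c$, and let $\sV$ be a bundle defined over $\bK(Y)$. Put
\[
P^Y_q\sV=\bK(Y)\otimes_{\bK(Y)^q}\sV .
\]
This is a vector space through the left factor, and we give it the lattices generated by $1\otimes\sV_v$. There are natural morphisms $P^Y_{pq}\sV\to P_q^Y\sV$ and $P^Y_q\sV\otimes P^Y_q\sV'\to P^Y_q(\sV\otimes\sV')$. Moreover, $P_1^Y\sV=\sV$, and
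\begin{align}
P^Y_q\bigl(\sV\otimes\sO(qD)\bigr)&=P^Y_q\sV\otimes\sO(qD),\label{eq:periodic}\\
\deg P^Y_q\sV&=q^c\Bigl(\deg\sV+\frac{q-1}2\,\rk\sV\cdot\deg K_{Y/T}\Bigr).\label{eq:jetdegree}
\end{align}
For \eqref{eq:jetdegree}, take \'etale coordinates $y$ at $v$ and a basis $e_l$ of $\sV_v$. The elements $(1\otimes y-y\otimes1)^I(1\otimes e_l)$ with $0\leq I_i<q$ form a basis of the lattice. The filtration by $|I|$ has as graded pieces the tensor products of $\sV$ with the truncated symmetric powers of $\Omega_{Y/T}$.

\begin{lemma}\label{lem:sections}
Suppose that $\deg K_{Y/T}\leq0$. Let $D$ be a divisor on $Y$ such that $\deg D\leq0$ and $U=V^0(D)$ is birational. Regard $U^{\cdot j}\subseteq H^0(jD)$ as a bundle over $T$, with the lattices induced by the direct image of $\sO_Y(jD)$. Then every $U^{\cdot j}$ is flat. Moreover, every $P_q^Y\sO$ is flat and lies in the category generated by the pullback of $U$ to $Y$.
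\end{lemma}

\begin{proof}
A non-zero element of $\Gamma(D,-\eps)$ spans a line of degree at least $-\eps$. So $U$ and all the $U^{\cdot j}$ are semi-positive.

The map $a\mapsto1\otimes a$ defines a morphism from the pullback of $U^{\cdot j}$ to $P^Y_q\sO(jD)$. By \eqref{eq:span}, it is surjective for $j\geq c(q-1)$. For such $j$ the target is therefore flat, by \eqref{eq:jetdegree}. Taking $q=1$ gives $\deg D=0$. By \eqref{eq:periodic}, the bundle $P^Y_q\sO(jD)$ is then flat for all $j$ and $q$.

For fixed $j$ and $q\gg0$, the morphism is injective by Lemma~\ref{lem:fields}, since $\bigcap_q\bK(Y)^q=\bK$. So $\deg U^{\cdot j}\leq0$, and $U^{\cdot j}$ is flat. Finally, if $j\gg0$ is divisible by $q$, then $P^Y_q\sO=P^Y_q\sO(jD)\otimes\sO(jD)^{-1}$. Both $P^Y_q\sO(jD)$ and $\sO(jD)$ are quotients of the pullback of $U^{\otimes j}$.
\end{proof}

Let $\sE$ be the space of Proposition~\ref{prop:threshold}(2). Put $\sE_j=\sE^{\cdot j}\subseteq\sE(j\Lambda)$ for $j\geq1$, and put $\lambda=\deg\Lambda$. By Lemma~\ref{lem:degree}, $\lambda\leq(n+2)\theta$. We make $\sE_j$ a bundle over $Z$ by giving it, at a place $z$, the lattice
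\[
\{a\in\sE_j\mid v(a)+j\Lambda_v\geq0\text{ for all places $v$ of $X$ over }z\}.
\]
Lemma~\ref{lem:lattice} shows that this does define a bundle. Fix a line bundle $\chi$ over $Z$ with $\chi^{\rk\sE}\cong\det\sE$.

\begin{proposition}\label{prop:flat}
We have $\deg K_{Z/T}\leq0$ and $\deg\chi=\lambda$. The bundle $P_q^Z\sE_j\otimes\chi^{-j}$ is flat for all $q$ and all $j\geq1$.
\end{proposition}

\begin{proof}
\emph{Step 1: lower bounds.} Let $t<\lambda$ lie in $\bZ[1/p]$, and let $0\neq a\in\sE\cap\Gamma(\Lambda+qNM,t)$. The divisors $M$ and $g^*A$ agree at all places. Hence $1\otimes a\in P_q^Z\sE$ has order at least $tH_z-qNA_z$ at every place $z$, and it spans a line of degree at least $t$. By \eqref{eq:dense}, such lines span $P_q^Z\sE$. Taking products, we see that $P^Z_q\sE_j$ is spanned by lines of degree at least $j\lambda-\eps$, for every $\eps>0$.

\emph{Step 2: the jets of $X$ are flat.} For a given $q$, put $\sP_i=P_q^X\sO(i\Lambda)\otimes\sO(-i\Lambda)$. This bundle has underlying space $E\otimes_{E^q}E$. It has degree zero by \eqref{eq:jetdegree}, and it depends only on $i$ modulo $q$ by \eqref{eq:periodic}. For $i\geq1$, the inclusion $\sE_i\subseteq E$ induces a map
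\begin{equation}\label{eq:evaluate}
g^*P_q^Z\sE_i\otimes\sO(-i\Lambda)\longrightarrow\sP_i .
\end{equation}
It is a morphism. At the places lying over places of $Z$, this holds by definition. At a place $v$ that is trivial on $R$, we have $M_v=0$, so $v(a)+i\Lambda_v\geq0$ for all $a\in\sE(i\Lambda)$.

The source of \eqref{eq:evaluate} is semi-positive by Step~1, and the map is surjective for $i\gg0$ by \eqref{eq:span}. So every $\sP_i$ is flat.

\emph{Step 3: the functions on $Z$ give a flat subalgebra.} Fix $j\geq1$, and put $R_q=E^qR$. By Lemma~\ref{lem:category}, the image
\[
\sQ=E\otimes_{E^q}R_q\sE_j\subseteq\sP_j
\]
of \eqref{eq:evaluate} is flat. Hence so is the kernel $\sR$ of the multiplication morphism $\sP_0\to\Hom(\sQ,\sP_j/\sQ)$. Explicitly,
\[
\sR=E\otimes_{E^q}\{a\in E\mid aR_q\sE_j\subseteq R_q\sE_j\}.
\]
We claim that $\sR=E\otimes_{E^q}R_q$ for $q\gg0$.

Choose $0\neq e\in\sE_j$. By Lemma~\ref{lem:fields}, the map $R_q\otimes_Re^{-1}\sE_{2j}\to E$ is injective for $q\gg0$. In particular $R_q\sE_j=R_q\otimes_R\sE_j$. The set in braces lies in $e^{-1}R_q\sE_j$, and it is obtained by applying $R_q\otimes_R(\,\cdot\,)$ to the kernel of
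\[
e^{-1}\sE_j\longrightarrow\Hom_R\bigl(\sE_j,\ e^{-1}\sE_{2j}/\sE_j\bigr).
\]
An element of this kernel preserves the finite-dimensional space $\sE_j$, so it is algebraic over $R$. The kernel is therefore $R$, and the claim follows.

\emph{Step 4: upper bounds.} Take $q\gg0$, and let $\fn$ be the kernel of $\sR\subseteq P^X_q\sO\to\sO$. By Lemma~\ref{lem:category}, the bundles $\fn/\fn^2$ and $\sQ/\fn\sQ$ are flat. Their underlying spaces are
\[
\fn/\fn^2=E\otimes_{R_q}\Omega_{R_q/E^q},\qquad\sQ/\fn\sQ=E\otimes_{R_q}R_q\sE_j=E\otimes_R\sE_j .
\]
The fields $E^qR^p=(R_{q/p})^p$ have intersection $R^p$. So Lemma~\ref{lem:fields} gives $[R_q:E^qR^p]=[R:R^p]=p^d$ for $q\gg0$, and $\fn/\fn^2$ has rank $d$. The two surjective morphisms
\begin{align*}
g^*\Omega_{Z/T}&\longrightarrow\fn/\fn^2,&da&\longmapsto1\otimes a-a\otimes1,\\
g^*\sE_j\otimes\sO(-j\Lambda)&\longrightarrow\sQ/\fn\sQ,&a&\longmapsto1\otimes a
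\end{align*}
are therefore bijective. Hence $\deg K_{Z/T}\leq0$ and $\deg\sE_j\leq j\lambda\rk\sE_j$.

By Step~1 with $q=1$, the last inequality is an equality, so $\deg\chi=\lambda$. For arbitrary $q$, the bundle $P_q^Z\sE_j\otimes\chi^{-j}$ is now semi-positive by Step~1, and it has degree at most zero by \eqref{eq:jetdegree}.
\end{proof}

\subsection{The monodromy along the Iitaka fibers}

Put
\[
U=V^0\bigl(K_{Z/T}+(d+2)A\bigr)\subseteq R .
\]
This space is birational by Lemmas~\ref{lem:functional}(3) and~\ref{lem:sharp}. By Proposition~\ref{prop:flat}, Lemma~\ref{lem:sections} applies to it. We also write $U$ for its pullback to $Z$. So $U$ is flat, and $P_q^Z\sO\in\langle U\rangle$ for every $q$.

The underlying space of $\sE_j$ is $\overline R\otimes_R\sE_j\subseteq\overline R\otimes_RE$. Since $R$ is algebraically closed in $E$, every element of the ring $\overline R\otimes_RE$ is nilpotent or invertible. We use the word ``nilpotent'' in the same sense for the twists of $\sE_j$ by line bundles.

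\begin{proposition}\label{prop:monodromy}
There are integers $a\geq0$ and $j\geq1$, a line bundle $\psi$ over $Z$ of degree $-j\lambda$, and a morphism $\beta\colon U^{\otimes a}\to\sE_j\otimes\psi$ whose image contains an element that is not nilpotent.
\end{proposition}

\begin{proof}
Let $G_q$ be the kernel of $\Pi\bigl(U\oplus(P_q^Z\sE\otimes\chi^{-1})\bigr)\to\Pi(U)$. By (T2), the maps $G_{pq}\to G_q$ are surjective. So we can choose maximal tori $S_q\subseteq G_q$ such that $S_{pq}$ maps onto $S_q$.

\emph{Step 1: $S_1$ acts on a separable base change of the Iitaka fiber.} The algebra $J_q=\overline R\otimes_{R^q}R$ underlying $P^Z_q\sO$ is local with residue field $\overline R$, and $G_q$ acts trivially on it. The flat bundles $P^Z_q\sE_j\otimes\chi^{-j}$ are quotients of tensor powers of $P_q^Z\sE\otimes\chi^{-1}$. Fix a generator of $\chi$, and set $\sE_0=R$. Then $S_q$ acts on the graded algebra
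\[
\bigoplus_{j\geq0}J_q\otimes_R\sE_j
\]
by $J_q$-linear automorphisms, compatibly in $q$. The weight spaces are direct summands as $J_q$-modules. By Nakayama's lemma, every weight already occurs for $q=1$, so it is a character of $S_1$.

Passing to the limit, we obtain a grading of the algebra $\bigoplus_j\widehat J\otimes_R\sE_j$ by the characters of $S_1$, where
\[
\widehat J=\varprojlim J_q=\overline R[[\tau_1,\dots,\tau_d]] .
\]
Here $R\to\widehat J$ sends a separating transcendence basis $y_i$ to $y_i+\tau_i$. These elements are $p$-independent, so $\widehat R=\Frac\widehat J$ is a separable extension of $R$.

The projective $R$-variety $\Sigma=\Proj\bigoplus_j\sE_j$ has function field $E$, because $\sE$ is birational. It is geometrically irreducible. So $\Sigma_{\widehat R}$ is integral, and its function field $\widehat E$ is separable over $E$. Each cocharacter of $S_1$ defines an action of $\mathbb G_m$ on $\Sigma_{\widehat R}$ over $\widehat R$.

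\emph{Step 2: $S_1$ is trivial.} Suppose it is not. It acts faithfully on $\sE\otimes\chi^{-1}$, and with determinant one by the choice of $\chi$. So it has two different weights, and some cocharacter gives a non-trivial action of $\mathbb G_m$ on $\Sigma_{\widehat R}$. Take the orbit of the generic point, and compose it with $\Sigma_{\widehat R}\to\Sigma\dashrightarrow F$. This gives a morphism
\[
\rho\colon\bP^1_{\widehat E}\longrightarrow F_{\widehat E}
\]
that sends $1$ to the generic point of $F$. It is not constant, since an action that fixes both $E$ and $\widehat R$ is trivial.

By separability, the derivations of $E$ over $\bK$ extend to $\widehat E$, and hence to $\bP^1_{\widehat E}$. They give global sections of $\rho^*T_F$ that span its fiber at $1$. So $\rho^*T_F$ is nef. Over an algebraic closure, factor $\rho$ through the normalization $\rho'\colon\bP^1\to F$ of its image. Then $\rho'^*T_F$ is nef and receives a non-zero map from $T_{\bP^1}$, so $\deg\rho'^*K_F<0$. This is impossible, because $M\sim m_0K$ is effective on $F$ and the curve passes through the generic point.

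\emph{Step 3: an invariant.} Put $G=G_1$. By Step~2, the reduced identity component $G^\circ_{\mathrm{red}}$ is unipotent. The group $G$ acts on the algebra $\bigoplus_j\sE_j\otimes\chi^{-j}$. The nilpotent elements of degree one form a proper subspace, stable under $G(\overline R)$. So there is a non-nilpotent element $e$ of degree one that $G^\circ(\overline R)$ fixes modulo nilpotents.

For $q\gg0$, the element $e^q$ is fixed by $G^\circ(\overline R)$. The product of its finitely many translates is fixed by $G_{\mathrm{red}}$, and a further $q$-th power of this product is fixed by the group scheme $G$. It is not nilpotent. Thus, for some $j\geq1$, the space $\sS\subseteq\sE_j\otimes\chi^{-j}$ of $G$-invariants contains a non-nilpotent element. By (T2), $\sS\in\langle U\rangle$.

\emph{Step 4: conclusion.} Both $\det U$ and $U^\vee\otimes\det U$ are quotients of tensor powers of $U$. So for some $b$, the bundle $\sS\otimes(\det U)^b$ is a quotient of a flat subbundle $\sT'$ of a finite sum $\sT$ of tensor powers of $U$. With $r=\rk(\sT/\sT')$, there are surjective morphisms
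\[
\sT^{\otimes(r+1)}\longrightarrow\textstyle\bigwedge^{r+1}\sT\longrightarrow\sT'\otimes\det(\sT/\sT')\longrightarrow\sS\otimes(\det U)^b\otimes\det(\sT/\sT').
\]
Put $\psi=\chi^{-j}\otimes(\det U)^b\otimes\det(\sT/\sT')$, and restrict to a suitable summand $U^{\otimes a}$ of $\sT^{\otimes(r+1)}$.
\end{proof}

\begin{corollary}\label{cor:divisor}
There is a divisor $D$ on $X$ such that $\deg D=0$, such that $\Gamma(D,-\eps)\neq0$ for every $\eps>0$, and such that $H^0(D+NM)$ is birational for $N\gg0$.
\end{corollary}

\begin{proof}
Write $\psi=\sO(\Psi)$ for a divisor $\Psi$ on a cover $Z'$ of $Z$ over which $\beta$ is defined. Composing $\beta$ with $\overline R\otimes_RE\to\overline E$ gives a non-zero $\bK$-linear map $\bar\beta\colon U^{\otimes a}\to\overline E$.

Let $T'\to T$ be a purely inseparable cover over which $U$ is defined. Let $\sU$ be the saturated subsheaf with generic fiber $U$ in the direct image on $T'$ of $\sO(K_{Z/T}+(d+2)A)$. Choose a cover $\pi\colon X'\to X$ such that $k(X')$ is normal over $k(X)$ and contains $k(T')$ and $k(Z')$. Then $\bar\beta$ is a rational map from the pullback of $\sU^{\otimes a}$ to $\sO_{X'}(j\pi^*\Lambda+g^*\Psi)$. It is regular at every place, because $\beta$ and \eqref{eq:evaluate} with $q=1$ are morphisms. So there is an effective divisor $\Delta$ of degree zero such that $\bar\beta$ is regular in codimension one as a map to $\sO_{X'}(D')$, where
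\[
D'=j\pi^*\Lambda+g^*\Psi+\Delta .
\]
This divisor has degree zero.

Let $\eps\in\bZ[1/p]$ be small and positive. The space $U$ is spanned by $\Gamma(K_{Z/T}+(d+2)A,-\eps)$. So there are $u_1,\dots,u_a$ in this set with $b=\bar\beta(u_1\otimes\dots\otimes u_a)\neq0$. Then $b\in k(X')\bK$ and
\[
\divi(b)+D'+a\eps H\geq0 .
\]
Let $q_0$ be the inseparable degree of $\pi$, and let $\delta=\prod_\sigma\sigma(b)^{q_0}$, where $\sigma$ runs over the automorphisms of $k(X')/k(X)$. Then $\delta$ is a non-zero element of $\Gamma(\pi_*D',-a\eps\deg\pi)$.

Hence $D=m_0\pi_*D'$ has the first two properties. Moreover, $D\geq m_0j(\deg\pi)\Lambda-g^*D_1$ for some divisor $D_1$ on $Z$. The space $H^0(m_0\Lambda)$ is birational, and $H^0(NA-D_1)\neq0$ for $N\gg0$ by \eqref{eq:big}. This gives the third property.
\end{proof}

\subsection{Descent of the generic fiber}

\begin{proof}[Proof of Theorem~\ref{thm:maxvar}]
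By Proposition~\ref{prop:threshold}(1), it suffices to derive a contradiction from $\theta<\infty$.

Let $D$ be the divisor of Corollary~\ref{cor:divisor}. The members of the linear system $|D|$ on $F$ have bounded multiplicities. Fix $N$ such that $Nm_0$ exceeds this bound and such that $H^0(B)$ is birational, where $B=D+NM$. By Proposition~\ref{prop:slope}, the divisor $B$ has slope at least $-\eps$ for every $\eps>0$. By Lemma~\ref{lem:sharp}, the space
\[
W=V^0\bigl(K+(n+2)B\bigr)
\]
is birational. Since $\deg K=\deg B=0$, Lemma~\ref{lem:sections} shows that all the $W^{\cdot j}$ are flat bundles over $T$.

These bundles lie in $\langle W\rangle$, and the multiplication maps between them are morphisms. By (T1), the graded algebra $\bigoplus_jW^{\cdot j}\otimes_{\bK}\overline{k(T)}$ is the base change of an algebra over the algebraically closed field $\Omega_0\subseteq\overline{k(T)}$ of Lemma~\ref{lem:category}. Its $\Proj$ is birational to the geometric generic fiber of $f$.

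Since $\deg H=1$, there is at least one place on $T$, so $\Omega_0\neq\overline{k(T)}$. Hence $\Var(f)<\dim T$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:intro} and its corollaries}\label{sec:proof}

The notation of Sections~\ref{sec:trace} and~\ref{sec:flat} is no longer in force. In this section $f\colon X\to T$ is a surjective morphism from a normal projective variety to a smooth projective variety. Its geometric generic fiber is integral and birational to an abundant smooth projective variety $F$. We put $K_{X/T}=K_X-f^*K_T$.

\subsection{Lemmas}

By flattening \cite[5.2.2]{RG71}, there is a birational morphism $T_1\to T$ from a normal projective variety such that the normalized main component $X_1$ of $X\times_TT_1$ is equidimensional over $T_1$. By Lemma~\ref{lem:reduced}, there is a cover $T'\to T_1$ such that the corresponding cover $X'$ of $X_1$ is smooth in codimension one over $T'$. We are free to replace $T'$ by a further cover. Let $\nu\colon\widetilde X\to X$ be the cover with function field $k(X')$.

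\begin{lemma}\label{lem:basechange}
Every global section of $mK_{X'/T'}$, viewed as a rational relative pluricanonical form, is a global section of $\nu^*(mK_{X/T})$.
\end{lemma}

\begin{proof}
We work near the generic point of a prime divisor of $X$. There $X_1\to X$ is an isomorphism, and the image of this point in $T_1$ has codimension at most one. Since $T$ is smooth, pullback of top forms from $T$ to $T_1$ gives $K_{X_1/T_1}\leq K_{X/T}$.

Both $X_1$ and $T_1$ are regular at these points, and $T'\to T_1$ is flat there. So $X_1\times_{T_1}T'$ is integral there, and its relative dualizing sheaf is the pullback of $\omega_{X_1/T_1}$. The trace map of the normalization $X'\to X_1\times_{T_1}T'$ embeds the direct image of $\omega_{X'/T'}$ in this line bundle, and it is the identity at the generic point. Hence $K_{X'/T'}\leq\nu^*K_{X/T}$ along every prime divisor of $\widetilde X$.
\end{proof}

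\begin{lemma}\label{lem:moduli}
After replacing $T'$ by a cover, there is a morphism $Y\to S$ that satisfies the assumptions of Theorem~\ref{thm:maxvar} and has the following properties:
\begin{enumerate}
\item $\dim S=\Var(f)$, $k(S)\subseteq k(T')$, and $k(X')=\Frac\bigl(k(Y)\otimes_{k(S)}k(T')\bigr)$;
\item every prime divisor of $X'$ has its center on $Y$ in the smooth locus of $Y\to S$.
\end{enumerate}
Consequently, global sections of $mK_{Y/S}$ pull back to global sections of $mK_{X'/T'}$.
\end{lemma}

\begin{proof}
Let $k_0$ be a field as in Definition~\ref{def:abundant}, of transcendence degree $\Var(f)$. Spread out $F$, together with its birational map to the base change of a $k_0$-variety, over a finitely generated $k_0$-algebra. Specializing at a general closed point gives a \emph{smooth} projective $k_0$-variety $F_0$ whose base change is birational to $F$. It is abundant by Lemma~\ref{lem:abundant}.

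Choose a morphism $Y\to S$ of normal projective varieties with $\overline{k(S)}=k_0$ and with geometric generic fiber $F_0$. It has maximal variation, by the minimality of $k_0$. It is smooth over a dense open set $S^\circ\subseteq S$. After enlarging $T'$, property (1) holds.

Only finitely many prime divisors of $X'$ have their center on $S$ outside $S^\circ$. Their restrictions to $k(Y)$ are non-trivial, hence divisorial. We turn them into prime divisors of $Y$ by normalized blow-ups with centers over $S\setminus S^\circ$. Next we flatten $Y\to S$ by a blow-up of $S$ away from $S^\circ$, and normalize. Finally we apply Lemma~\ref{lem:reduced} to make $Y\to S$ smooth in codimension one, and we enlarge $T'$ so that (1) still holds.

Each prime divisor of the new $X'$ lies over a prime divisor of the old one. So its center on $Y$ either lies over $S^\circ$ or is a prime divisor of $Y$. This proves (2). The last assertion follows by pulling back relative differential forms at each prime divisor of $X'$.
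\end{proof}

\subsection{The proof}

\begin{theorem}\label{thm:general}
Let $f\colon X\to T$ be a surjective morphism from a normal projective variety to a smooth projective variety over $k$. Suppose that its geometric generic fiber is integral and birational to an abundant smooth projective variety $F$. Then $\kappa(K_{X/T})\geq\kappa(F)+\Var(f)$. If $\kappa(T)\geq0$, then also
\[
\kappa(K_X)\geq\kappa(F)+\max\{\kappa(T),\Var(f)\}.
\]
\end{theorem}

\begin{proof}
Take $h\colon Y\to S$ as in Lemma~\ref{lem:moduli}, and let $H$ be an ample Cartier divisor on $S$. Let $I\subseteq k(Y)$ be the field generated over $k(S)$ by the ratios of pluricanonical forms of equal degree on the generic fiber of $h$. It has transcendence degree $\kappa(F)$ over $k(S)$.

For $m_0$ sufficiently divisible and $j\gg0$, the field $I$ is generated over $k$ by ratios of global sections of $m_0K_{Y/S}+jh^*H$. By Theorem~\ref{thm:maxvar}, it is therefore generated by ratios of global sections of $mK_{Y/S}$, for all sufficiently divisible $m$. By Lemmas~\ref{lem:moduli} and~\ref{lem:basechange}, these are also sections of $\nu^*(mK_{X/T})$. Iitaka dimension is unchanged by pullback to a cover, so
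\[
\kappa(K_{X/T})\geq\operatorname{trdeg}_kI=\kappa(F)+\Var(f).
\]

Suppose that $\kappa(T)\geq0$. Let $I_T\subseteq k(T)$ be the field generated by the ratios of sections of $mK_T$, for $m$ sufficiently divisible. Multiplying the two kinds of sections shows that the ratios of sections of $\nu^*(mK_X)$ generate a field containing both $I$ and $I_T$. By Lemma~\ref{lem:moduli}(1), the fields $I$ and $k(T')$ are algebraically independent over $k(S)$. Hence
\[
\kappa(K_X)\geq\kappa(F)+\operatorname{trdeg}_k\bigl(k(S)\,I_T\bigr)\geq\kappa(F)+\max\{\kappa(T),\Var(f)\}.\qedhere
\]
\end{proof}

Theorem~\ref{thm:intro} is the case in which $X$ is smooth.

\begin{proof}[Proof of Corollary~\ref{cor:cases}]
If $\kappa(F)=-\infty$, there is nothing to prove. Otherwise $F$ is abundant by Lemma~\ref{lem:abundant}. In case (2) we use that a curve or surface with $\kappa\geq0$ has a good minimal model in every characteristic \cite{Bad01}. Now apply Theorem~\ref{thm:intro}.
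\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hodge}]
The sheaf $f_*\omega^m_{X/T}$ is a line bundle whose pullback is $\omega^m_{X/T}$. So its Iitaka dimension equals $\kappa(K_{X/T})$. The geometric generic fiber is abundant of Kodaira dimension zero, and Theorem~\ref{thm:intro} applies.
\end{proof}

\end{document}
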